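\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{notation}{Notation}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ii}{{\rm i}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
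\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1:} {\sl #2}\par\smallskip\noindent}

\title{\bf Singular KAM theory without analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent\footnotesize
We estimate the measure of the set of points which lie on no KAM torus, primary or secondary, of the natural Hamiltonian $\frac12|y|^2+\e f(x)$ with $n\ge2$ degrees of freedom, when $f$ is only finitely differentiable. For {\sl every} potential of class $C^m$, with $m$ large, this measure is $O(\e^{1-\gamma/m})$, with $\gamma=\gamma(n)$ and uniformly in $f$. For almost every such potential it is $O(\e)$, the order predicted by Arnol'd, Kozlov and Neishtadt.

\smallskip\noindent
MSC2020 numbers: 37J40, 37J35, 70H08\\
Key words: Nearly--integrable systems. Secondary tori. Non--torus set. Finitely differentiable KAM theory. Complex action variables.
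\end{abstract}

\section{Introduction}

A perturbation of size $\e$ of a non--degenerate integrable system leaves invariant tori which fill a bounded phase space up to a set of measure $O(\sqrt\e)$; see \cite{Laz}, \cite{Nei}, \cite{P82} and, for recent results in finite smoothness, \cite{Bou}, \cite{Kou}. The pendulum shows that this is sharp for {\sl primary} tori, the deformations of the unperturbed ones. It also shows that the missing region may be filled by {\sl secondary} tori, lying inside separatrices. Arnol'd, Kozlov and Neishtadt \cite[\S~6.3.3]{AKN} conjectured that, once all tori are counted, the remaining `non--torus set' of a generic system with three or more degrees of freedom has measure of order $\e$, which is the size of the zones where two resonances overlap.

\smallskip\noindent
Secondary tori at one simple resonance of an analytic system, away from separatrices and under a twist condition, were constructed by Medvedev, Neishtadt and Treschev \cite{MNT}. The closest work to ours is the `singular KAM theory' of Biasco and Chierchia \cite{BCs}. They prove that the non--torus set of $\frac12|y|^2+\e f(x)$ has measure $O(\e|\log\e|^{11n+4})$ if $f$ belongs to a generic class of real--analytic potentials. An extension to convex integrable parts is outlined in \cite{BBCZ}.

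\smallskip\noindent
That theory rests on the description, in \cite{BCa}, of the complex Arnol'd--Liouville map near the separatrices of an analytic Morse potential, and on a theorem showing that the twist is small only on a small set. Neither has an analogue for smooth potentials. The averaged potential at a resonance may then have flat pieces and infinitely many critical values, and its twist may vanish on an open set. We know of no earlier general bound better than $O(\sqrt\e)$ in the smooth category.

\smallskip\noindent
Our main results are Theorem~\ref{smooth} and Theorem~\ref{main}.\\
Theorem~\ref{smooth} gives the bound $O(\e^{1-\gamma/m})$ for every $C^m$ potential, and the conjectured bound $O(\e)$ for almost every one.\\
Theorem~\ref{main} is a quantitative version covering all regularity classes at once. It also shows that, generically, the non--torus set concentrates at double resonances, and it removes the logarithm from the estimate of \cite{BCs}.

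\smallskip\noindent
Two observations take the place of the twist theorem. Rescale the actions by $\sqrt\e$ and consider the family $\frac12|y|^2+sf(x)$, $1\le s\le2$. At a simple resonance, to leading order, the slow frequency scales like $\sqrt s$ while the fast ones do not depend on $s$. So the frequency map, as a function of the actions {\sl and of $s$}, is a submersion whether or not there is twist. This gives tori for most $s$, and that suffices, because the members of the family are rescalings of one another.

Secondly, at distance $\la$ from double resonances the leading order is corrected by terms of size $\la^{-2}$. In \S~\ref{actions} we show that, after a Fourier truncation, these matter only at energies within about $\la^{-2}$ of the complex critical values of the averaged potential, however degenerate it is. Such layers have area at most about $1/\la$, and this produces the exponent $1$.

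\smallskip\noindent
The local analysis is carried out in \S~\ref{local} and the estimates are added up in \S~\ref{global}. Appendix~\ref{appKAM} proves a KAM theorem with a parameter, and Appendix~\ref{appLem} two auxiliary lemmata.

\smallskip\noindent
Several ingredients are classical. Using parameters in place of the twist condition is the idea behind the theorems of R\"ussmann and Herman (\cite{Rus}, \cite{Fej}). Appendix~\ref{appKAM} follows Arnol'd's scheme \cite{A63}, combined with Moser's approximation by analytic functions as in \cite{Sal}. The division into non--resonant, simply resonant and doubly resonant zones is as in \cite{BCs}, except that we use it on all dyadic scales.

\section{Natural systems and their non--torus set}

Let $n\ge2$ and $\T^n:=\R^n/2\pi\Z^n$. We consider
\begin{equation}\label{ham}
H_\e(y,x)=\tfrac12|y|^2+\e f(x)\,,\qquad (y,x)\in\R^n\times\T^n\,,
\end{equation}
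where $f=\sum f_le^{\ii l\cdot x}$ is real and, without loss of generality, $f_0=0$. We write $|l|_1:=\sum|l_j|$, and `$\meas$' denotes Lebesgue outer measure.

\begin{definition}
A {\bf KAM torus} of a Hamiltonian is the image of a $C^1$ embedding $\Xi$ of $\T^n$ such that all the curves $t\mapsto\Xi(\theta+\omega t)$ are orbits, for some Diophantine $\omega\in\R^n$. The homotopy class of $\Xi$ is arbitrary. The {\bf non--torus set} $\cN_\e(f)$ is the set of points of $\{|y|<1\}\times\T^n$ lying on no KAM torus of $H_\e$.
\end{definition}

\begin{theorem}\label{smooth}
There exist $m_0$ and $\gamma$, depending only on $n$, such that the following holds for every integer $m\ge m_0$.

\smallskip\noindent
{\rm(i)} {\bf(Every potential)} There is $C=C(n,m)$ such that, if $\|f\|_{C^m}\le1$, then
$$\meas\cN_\e(f)\le C\,\e^{1-\gamma/m}\,,\qquad\forall\ 0<\e\le1\,.$$
{\rm(ii)} {\bf(Almost every potential)} There is $f_*\in C^m(\T^n)$ such that, for every $f\in C^m(\T^n)$ and Lebesgue almost every $t\in\R$,
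$$\sup_{0<\e\le1}\ \e^{-1}\meas\cN_\e(f+tf_*)<\infty\,.$$
\end{theorem}

\noindent
Thus the bound $O(\e)$ is prevalent in $C^m$ in the sense of \cite{HSY}. The quantitative version requires two definitions.

\begin{definition}
An {\bf $r$--weight} is a non--decreasing subadditive function $\f$ on $[0,\infty)$ with $\f(t)\ge r\log(1+t)$. We set
$\|f\|_\f:=\sum_l|f_l|e^{\f(|l|_1)}$.
\end{definition}

\noindent
Let $\cG$ be the set of primitive vectors of $\Z^n$ whose first non--zero entry is positive. For $k\in\cG$, the averaged potential at the resonance $k\cdot y=0$ is $\pi_kf(q):=\sum_{j\in\Z}f_{jk}e^{\ii jq}$.

\begin{definition}
The potential $f$ is {\bf $(\f,B)$--nonflat} if
\begin{equation}\label{nonflat}
\meas\{q\in\T:\ |\pi_kf(q)-a|\le\eta\}\le B\,e^{\f(|k|_1)}\,\eta^{1/4}\,,\qquad\forall\ k\in\cG,\ a\in\R,\ \eta>0\,.
\end{equation}
\end{definition}

\begin{theorem}\label{main}
There exist $r_0$, $M$ and $C$, depending only on $n$, with the following properties. Let $\f$ be an $r_0$--weight, $\|f\|_\f\le1$ and $0<\e\le1/2$. For $t\ge1$ let $K(t)$ be the least integer $K\ge1$ with $\f(K)\ge M\log t$.

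\smallskip\noindent
{\rm(i)} One has\quad $\meas\cN_\e(f)\le C\,\e\,|\log\e|\,K(1/\e)^{2n+4}$.

\smallskip\noindent
{\rm(ii)} If $f$ is $(\f,B)$--nonflat, then\quad $\meas\cN_\e(f)\le C(1+B)\,\e$.

\smallskip\noindent
{\rm(iii)} For $L\ge1$, let $\cD_{\e,L}$ be the set of $y$ such that $|k\cdot y|,|l\cdot y|\le L\sqrt\e$ for two independent $k,l\in\Z^n$ with $|k|_1,|l|_1\le L$. If $f$ is $(\f,B)$--nonflat, then
$$\meas\big(\cN_\e(f)\setminus(\cD_{\e,L}\times\T^n)\big)\le C(1+B)\,L^{-1/24}\,\e\,.$$
\end{theorem}

\noindent
For an $r$--weight one has
\begin{equation}\label{Kbound}
K(t)\le t^{M/r}\,.
\end{equation}
The next lemma, proved in Appendix~\ref{appprev}, shows that \eqref{nonflat} is typical.

\begin{lemma}\label{prev}
Let $\f$ be an $(n+1)$--weight and $f_*:=\sum_{k\in\cG}e^{-2\f(|k|_1)}\cos k\cdot x$. Then $\|f_*\|_\f<\infty$. If $\|f\|_\f<\infty$, then for almost every $t\in\R$ the potential $f+tf_*$ is $(\f,B)$--nonflat for some $B$.
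\end{lemma}

\begin{proof}[\bf Proof of Theorem~\ref{smooth}]
Let $m>\max\{r_0+n,3n\}$ and $\f(t):=(m-n)\log(1+t)$. By the Cauchy--Schwarz inequality, $\|f\|_\f\le C(n,m)\|f\|_{C^m}$. Multiplying $f$ by a constant amounts to rescaling $\e$. Hence (i) follows from Theorem~\ref{main}--(i) and \eqref{Kbound}, with $\gamma=(4n+8)M+1$. Since $m>3n$, the function $f_*$ of Lemma~\ref{prev} is of class $C^m$, and (ii) follows from Theorem~\ref{main}--(ii).
\end{proof}

\begin{remark}
(i) For every $C^\infty$ potential we get $O(\e^{1-\delta})$ for all $\delta>0$. For every Gevrey potential, taking $\f(t)=\sigma t^a+r_0\log(1+t)$ with $0<a\le1$, we get $O(\e|\log\e|^{1+(2n+4)/a})$.

\smallskip\noindent
(ii) The class of \cite{BCs} consists of the $f$ with $|f_l|\le e^{-\sigma|l|_1}$ such that $|f_k|\ge\delta|k|_1^{-n}e^{-\sigma|k|_1}$ for all large $k\in\cG$ and every $\pi_kf$ is Morse with distinct critical values. For large $k$, the function $\pi_kf/(2|f_k|)$ is then $C^2$--close to a shifted cosine. So the left side of \eqref{nonflat} is at most a constant times $(\eta/|f_k|)^{1/4}$, and Theorem~\ref{main}--(ii) applies with $\f(t)=\sigma t/2+r_0\log(1+t)$.

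\smallskip\noindent
(iii) No exponent larger than $1$ is possible in Theorem~\ref{smooth}--(i). Let $f$ depend only on $(x_1,x_2)$ and equal $a(x_1^2+x_2^2)+{\rm const}$ near the origin, with $a>0$. The orbits trapped in this well fill a set of measure of order $\e$, and their closures have dimension less than $n$.

\smallskip\noindent
(iv) By scaling, the results can be stated with no small parameter. For instance, if $n=2$, then for almost every $f\in C^m$ the KAM tori of $\frac12|y|^2+f(x)$ fill all of $\R^2\times\T^2$ up to a set of {\sl finite} volume.

\smallskip\noindent
(v) We do not know whether $O(\e)$ holds for all smooth potentials. We prove no lower bound for generic ones, and we do not address the exponential smallness expected for analytic systems with $n=2$ away from $y=0$. No attempt is made to optimize $m_0$ and $\gamma$.
\end{remark}

\section{Analytic properties of actions for arbitrary potentials}\label{actions}

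In this section $V$ is a real trigonometric polynomial of degree at most $K\ge1$, with $|V|\le1$ on $\T$. Nothing is assumed about its critical points. Let $\cC\subset\C$ be the set of values of $V$ at the complex zeros of $V'$. It has at most $2K$ elements (one, if $V$ is constant).

\begin{definition}
Let $0<\eta\le1$. A real number $e$ is {\bf $\eta$--regular} if $e\ge2$ or $\dist(e,\cC)\ge\eta$.
\end{definition}

\noindent
Fix a real point $(v_0,q_0)$ whose energy $e_0:=\frac12v_0^2+V(q_0)$ is $\eta$--regular, and let $T_0$ be the period of the orbit of $\frac12v^2+V(q)$ through it. Consider
\begin{equation}\label{F}
F(v,q,w):=\tfrac12v^2+V(q)+U(v,q,w)\,,
\end{equation}
where $w$ is a vector of parameters, and $U$ is real--analytic, $2\pi$--periodic in $q$, and satisfies
\begin{equation}\label{U}
|U|\le\kappa\qquad\text{for}\quad|v|\le\sqrt{2e_0+2}+2\,,\quad|\Im q|\le1/K\,,\quad|w-w_0|\le1/2\,,
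\end{equation}
with $w_0$ real. Here, and in the next proposition, $|w-w_0|$ is the maximum norm.

\begin{proposition}\label{action}
There are absolute constants $0<c_0\le1/16$ and $C$ such that the following holds. Let $\delta:=c_0\eta/K$ and $0<\vartheta\le c_0$, and assume $\kappa\le\vartheta\delta/2$. Then there is a real--analytic function $J(e,w)$, holomorphic for $|e-e_0|<\vartheta\delta$, $|w-w_0|<1/4$, with the following properties.

\smallskip\noindent
{\rm(i)} {\bf(Estimates on complex domains)} One has
\begin{equation}\label{Jest}
\Big|\frac{2\pi\,\partial_eJ}{T_0}-1\Big|\le C\vartheta\,,\qquad|\partial_wJ|\le C\kappa T_0\,,\qquad\frac1{K+\sqrt{e_0+1}}\le T_0\le\frac C{\sqrt\delta}\,.
\end{equation}
{\rm(ii)} {\bf(Real orbits)} For real $(e,w)$ one has $J=\frac1{2\pi}\oint_{\cO(e,w)}v\,dq$, where $\cO(e,w)$ is an analytic family of periodic orbits of $F$ of energy $e$. The orbit with $w=w_0$ and $e=F(v_0,q_0,w_0)$ passes through $(v_0,q_0)$.

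\smallskip\noindent
{\rm(iii)} {\bf(Transversality)} The orbit $\cO(e,w)$ consists of at most four arcs, whose endpoints have $q$--coordinates independent of $(e,w)$. Each arc is either a graph over $q$ on which $|\partial_vF|\ge\sqrt\delta$, or a graph over $v$ on which $|\partial_qF|\ge\eta/C$.
\end{proposition}

\begin{remark}
For Morse potentials, perturbative bounds of the same kind are given in \cite[Theorem 3.1--(iv)]{BCa}, with constants depending on the Morse constant. What matters below is that the condition on $\kappa$ is {\sl linear} in $\eta$ for every $V$.
\end{remark}

\begin{proof}[\bf Proof]
We write $J$ as an integral over a contour which does not depend on $(e,w)$.

\step1{The contour}
If $e_0>\max V$, then $e_0-V\ge\eta$ on $\T$. We let $\Gamma$ be the real circle, oriented by the motion, and $\bar v(q):={\rm sign}(v_0)\sqrt{2(e_0-V(q))}$.

Otherwise $V$ is not constant, the disc $D:=\{|\zeta-e_0|<\eta\}$ does not meet $\cC$, and the orbit oscillates between two turning points $q_-<q_+$. Now $V$ is a rational function of $e^{\ii q}$ with poles at $0$ and $\infty$, so it is an unbranched covering over $D$. Hence there are univalent maps $\psi_\pm:D\to\C$ with $V\circ\psi_\pm={\rm id}$ and $\psi_\pm(e_0)=q_\pm$. They send the real diameter of $D$ to real intervals of length at most $2\pi$.

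By Koebe's distortion theorem \cite[Theorem 1.3]{Pom}, for $|\zeta-e_0|\le\eta/2$ both $|\psi_\pm'(\zeta)|$ and $|\psi_\pm(\zeta)-q_\pm|/|\zeta-e_0|$ are comparable to $|\psi_\pm'(e_0)|$, with absolute constants. In particular,
\begin{equation}\label{koebe}
|\psi'_\pm(\zeta)|\le C/\eta\qquad\text{for }|\zeta-e_0|\le\eta/2\,.
\end{equation}
We fix $c_0$ so that $|\psi_\pm-q_\pm|\le1/K$ for $|\zeta-e_0|\le8\delta$.

Set $a_\pm:=\psi_\pm(e_0-\delta)$. Then $q_-<a_-<a_+<q_+$. Moreover $V\le e_0-\delta$ on $[a_-,a_+]$, because the critical values attained there are at most $e_0-\eta$. Let $\Gamma$ run from $a_-$ to $a_+$ on the real axis, then along the loop $\psi_+(\{|\zeta-e_0|=\delta\})$, back to $a_-$, and along the corresponding loop around $q_-$. Continue $\bar v(q):=\sqrt{2(e_0-V(q))}$ along $\Gamma$, starting with the positive root. It changes sign after each loop, so it returns to its initial value.

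In both cases
\begin{equation}\label{gamma}
|\bar v|^2\ge2\delta\ \text{ on }\Gamma\,,\qquad\oint_\Gamma\frac{dq}{\bar v}=T_0\,,\qquad\oint_\Gamma\frac{|dq|}{|\bar v|}\le CT_0\,.
\end{equation}
For the last inequality, note that the contribution of a loop and the time spent between $a_\pm$ and $q_\pm$ are both comparable to $|\psi'_\pm(e_0)|\sqrt\delta$. Together with \eqref{koebe}, this also gives $T_0\le C/\sqrt\delta$.

For a rotation, $T_0\ge2\pi/\sqrt{2e_0+2}$. For an oscillation, the velocity solves $\ddot\xi+V''(q(t))\xi=0$, and $|V''|\le K^2$ by Bernstein's inequality. Sturm's comparison theorem then gives $T_0\ge2\pi/K$.

\step2{Holomorphic continuation}
For $q\in\Gamma$ put $v=\bar v(q)+\xi$. The equation $F=e$ becomes
$$\bar v\xi+\tfrac12\xi^2=e-e_0-U\,.$$
On the circle $|\xi|=\min\{|\bar v|/2,1\}$ the left side has modulus at least $3\delta/4$, and the right side at most $2\vartheta\delta$. By Rouch\'e's theorem there is exactly one solution inside the circle. It is holomorphic in $(q,e,w)$ and satisfies $|\xi|\le3\vartheta\delta/|\bar v|\le\frac32\vartheta|\bar v|$.

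By Cauchy estimates $|\partial_vU|\le\kappa\le\vartheta|\bar v|$. So, along this solution $v(q,e,w)$,
\begin{equation}\label{Fv}
|\partial_vF-\bar v|\le3\vartheta|\bar v|\,.
\end{equation}
Define $J:=\frac1{2\pi}\oint_\Gamma v(q,e,w)\,dq$. Since $\partial_ev=1/\partial_vF$, $\partial_wv=-\partial_wU/\partial_vF$ and $|\partial_wU|\le4\kappa$, claim (i) follows from \eqref{gamma} and \eqref{Fv}.

\step3{Real orbits}
Let $(e,w)$ be real. Over the real parts of $\Gamma$ the solution $v$ is real, and $|\partial_vF|\ge\sqrt\delta$ by \eqref{Fv}. For a rotation this proves (ii) and (iii).

For an oscillation, use $\zeta=V(q)$ as a coordinate near $q_\pm$. The equation $F=e$ reads
$$\zeta-e_0=e-e_0-\tfrac12v^2-U(v,\psi_\pm(\zeta),w)\,.$$
For every complex $v$ with $|v|<2\sqrt\delta$ it has, by Rouch\'e's theorem, exactly one solution $\zeta_\pm(v)$ in $|\zeta-e_0|<4\delta$. This solution is holomorphic in $v$ and real for real $v$. On it, Cauchy estimates give $|\partial_\zeta(U\circ\psi_\pm)|\le1/2$. Hence $|\partial_qF|\ge|V'|/2\ge\eta/C$, by \eqref{koebe}.

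On the loop around $q_\pm$, the solution of Step~2 has $|v|<2\sqrt\delta$ and $|\zeta-e_0|=\delta$. So it describes a path in the graph of $\zeta_\pm$, which is a disc. The integral of $v\,dq$ along this path therefore equals the integral along the real arc of the graph with the same endpoints.

The two real branches over $[a_-,a_+]$ and these two real arcs form a closed regular curve in $\{F=e\}$. It is run in the direction of the flow and meets each of its two points with $v=0$ once. This is $\cO(e,w)$. The last claim of (ii) follows from the uniqueness in the two applications of Rouch\'e's theorem.
\end{proof}

\section{The Arnol'd--Liouville map at simple resonances}\label{local}

From now on $\f$ and $f$ are as in Theorem~\ref{main}. We study
$$H^s(y,x):=\tfrac12|y|^2+sf(x)\,,\qquad s\in[1,2]\,,$$
and denote by $\cN$ the set of $(y,x,s)$ such that $(y,x)$ lies on no KAM torus of $H^s$. The tori will be produced by the following statement, proved in Appendix~\ref{appKAM}.

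\begin{proposition}\label{kam}
There are $r_1\in\mathbb N$ and $\mu_0>0$, depending only on $n$, such that the following holds for $0<\mu\le\mu_0$. Let $Q$ be a closed cube of side $\mu$ in the space $\R^{n+1}$ of the variables $u=(I,s)$, and let $Q_\mu$ be its complex $\mu$--neighborhood in the maximum norm. Let $h$ be real--analytic on $Q_\mu$, and assume that $\omega:=\partial_Ih$ satisfies
\begin{equation}\label{subm}
|\partial_u\omega|\le1/\mu\ \text{ on }Q_\mu\,,\qquad|\partial_u(\ell\cdot\omega)|\ge\mu|\ell|\ \text{ on }Q_\mu\cap\R^{n+1}\,,\ \ \forall\ \ell\in\R^n\,.
\end{equation}
Let $P(u,\theta)$ be a real function on $(Q_\mu\cap\R^{n+1})\times\T^n$ with $\|P\|_{C^{r_1}}\le\mu^{r_1}$. Then the points $(I,s,\theta)\in Q\times\T^n$ such that $(I,\theta)$ lies on no KAM torus of $h+P$, at that value of $s$, form a set of measure at most $\mu\meas(Q\times\T^n)$.
\end{proposition}

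\noindent
No bound on $\omega$ itself is required. This is important, because $|y|$ will be arbitrarily large.

\begin{notation}
The integer $M\ge2$ is fixed at the end of this section, in terms of $n$ only. Then we set
$$r_0:=\max\{2r_1,\ 24(2n+6)M\}\,.$$
We write $X\lessdot Y$ if $X\le CY$ with $C=C(n,M)$. The letter $c$ denotes positive {\sl exponents} depending on $n$ but {\sl not on $M$}. The scale $\la$ is at least $\la_0=\la_0(n,M)$, which is as large as needed, and $K:=K(\la)$. By \eqref{Kbound}, $K\le\la^{1/100}$ and $MK\le\la^{1/10}$.

A map is {\sl moderate} if, for each $m\ge1$, its derivatives of order $m$ are bounded by $C(n,M,m)\la^{c(n,m)}$.
\end{notation}

\noindent
Let $f^K:=\sum_{|l|_1\le K}f_le^{\ii l\cdot x}$. Since $r_0\ge2r_1$ and $\f(K)\ge M\log\la$,
\begin{equation}\label{tail}
\sum_{|l|_1>K}(1+|l|_1)^{r_1}|f_l|\le e^{-\f(K)/2}\le\la^{-M/2}\,.
\end{equation}
We shall use the following normal form, proved in Appendix~\ref{appnf}.

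\begin{lemma}\label{nf}
Let $\Lambda=\{0\}$ or $\Lambda=\Z k$ with $k\in\cG$. Let $\sqrt\la\le\alpha\le\la$ and $y_*\in\R^n$. Assume that $|l\cdot y_*|\ge\alpha$ for all $l\in\Z^n\setminus\Lambda$ with $|l|_1\le MK$. Then, on the complex domain
$$|y-y_*|_\infty<\varrho:=\frac\alpha{16MK}\,,\qquad|\Im x|_\infty<\frac1{2K}\,,\qquad|s|<4\,,$$
there is a real--analytic family of symplectic embeddings $\Phi_s$, with $|\Phi_s^{\pm1}-{\rm id}|\lessdot K/\alpha$, such that
$$\big(\tfrac12|y|^2+sf^K\big)\circ\Phi_s=\tfrac12|y|^2+s\sum_{l\in\Lambda,\,|l|_1\le K}f_le^{\ii l\cdot x}+\sum_{l\in\Lambda,\,|l|_1\le MK}G_l(y,s)e^{\ii l\cdot x}+\mathcal R\,,$$
where
\begin{equation}\label{nfest}
\sum_le^{\f(|l|_1)}\sup|G_l|\lessdot K^2/\alpha^2\,,\qquad|\mathcal R|\lessdot\la^{-M/2}\,.
\end{equation}
\end{lemma}

\noindent
The doubly resonant zone at scale $\la$ is
$$\cD(\la):=\big\{y:\ |k\cdot y|,|l\cdot y|\le\la\ \text{ for two independent }k,l\in\Z^n\text{ with }|k|_1,|l|_1\le MK(\la)\big\}\,.$$
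It increases with $\la$. We call $y_*$ {\sl resonant at scale $\la$} if $|k\cdot y_*|\le(4+\sqrt n)MK$ for some $k\in\cG$ with $|k|_1\le MK$.

\begin{proposition}\label{cube}
Let $y_*\notin\cD(\la)$ and let $\cQ$ be the closed unit cube centered at $y_*$. Then
$$\meas\big(\cN\cap(\cQ\times\T^n\times[1,2])\big)\lessdot\la^{-4}+b\,,$$
where $b=0$ if $y_*$ is not resonant at scale $\la$, and $b=K^3\la^{-1}$ if it is. In the latter case, if $f$ is $(\f,B)$--nonflat, one may also take $b=(1+B)K^5\la^{-13/12}$.
\end{proposition}

\begin{proof}[\bf Proof]
Set $\mu:=\la^{-N}$, where $N=N(n)\ge4$ is chosen in Step~5.

\step1{Reduction to the normal form}
There are two cases.
\begin{itemize}
\item[(a)] $|l\cdot y_*|\ge\sqrt\la$ whenever $0<|l|_1\le MK$. We apply Lemma~\ref{nf} with $\Lambda=\{0\}$ and $\alpha=\sqrt\la$.
\item[(b)] $|k\cdot y_*|<\sqrt\la$ for some $k\in\cG$ with $|k|_1\le MK$. Since $y_*\notin\cD(\la)$, we may apply Lemma~\ref{nf} with $\Lambda=\Z k$ and $\alpha=\la$.
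\end{itemize}
Let $\cQ'$ be the cube of side $2$ centered at $y_*$. The map $\Phi_s$ preserves volume, sends KAM tori to KAM tori, and $\Phi_s(\cQ'\times\T^n)\supseteq\cQ\times\T^n$. So it suffices to estimate the non--torus set of the family $H^s\circ\Phi_s$ in $\cQ'\times\T^n\times[1,2]$.

This Hamiltonian differs from its normal form by $P':=\mathcal R+s(f-f^K)\circ\Phi_s$. By Cauchy estimates, \eqref{tail} and \eqref{nfest}, at real points
\begin{equation}\label{Pprime}
\|P'\|_{C^{r_1}}\le\la^{c-M/2}\,.
\end{equation}

In case (a) the normal form is $h=\frac12|y|^2+G_0(y,s)$, and its Hessian in $y$ is close to the identity. If $M$ is large in terms of $N$, Proposition~\ref{kam} applies on each cube of a grid of side $\mu$, and the non--torus set has measure $\lessdot\mu$. From now on we are in case (b).

\step2{The secular Hamiltonian and the discarded layers}
Write $y=p\,k/|k|+\hat y$ with $\hat y\in k^\perp$, and use orthonormal coordinates on $k^\perp$. Put
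$$q:=k\cdot x\,,\qquad v:=p/\sqrt s\,,\qquad w:=(s,\hat y)\,,\qquad V:=\pi_kf^K\,.$$
The normal form is
\begin{equation}\label{secular}
\tfrac12|\hat y|^2+G_0(\hat y,s)+s\,F(v,q,w)\,,
\end{equation}
with $F$ as in \eqref{F} and
$$sU=\sum_{j\ne0}G_{jk}(y,s)e^{\ii jq}+G_0(y,s)-G_0(\hat y,s)\,.$$
Let $|p|\le4\sqrt\la$, $|\hat y-\hat y_*|\le\sqrt\la$ and $|\Im q|\le1/K$. Then $y$ is within $\varrho/2$ of $y_*$. By \eqref{nfest}, the sum over $j\neq0$ is $\lessdot e^{-\f(|k|_1)}K^2\la^{-2}$. By Cauchy estimates, the difference of the other two terms is $\lessdot|p|K^3\la^{-3}$. So, for $s$ within $1/2$ of $[1,2]$,
\begin{equation}\label{kappa}
|U|\le\kappa:=C(n,M)\,K^3\big(e^{-\f(|k|_1)}\la^{-2}+\la^{-5/2}\big)\,,
\end{equation}
where we take $C(n,M)\ge1$. Let $\vartheta=\vartheta(n)\le c_0$ be the constant fixed in Step~4, and set
$$\eta:=\frac{2K\kappa}{c_0\vartheta}\,,\qquad\text{so that}\qquad\kappa=\frac{\vartheta\delta}2\,,\qquad\la^{-5/2}\le\eta\lessdot K^4\la^{-2}\,.$$

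Call a point of $\cQ'\times\T^n\times[1,2]$ {\sl good} if $\frac12v^2+V(q)$ is $\eta$--regular, and {\sl bad} otherwise. A bad point has $|p|\le4$, so bad points exist only if $y_*$ is resonant at scale $\la$.

For real $a'$, the set $\{v:|\frac12v^2-a'|<\eta\}$ has length $\lessdot\eta/\sqrt{\eta+|a'|}$. Also, $x\mapsto k\cdot x$ sends Haar measure to Haar measure. So the measure $b'$ of the bad set satisfies
\begin{equation}\label{layers}
b'\lessdot K\,\sup_{a\in\R}\int_\T\frac{\eta\,dq}{\sqrt{\eta+|V(q)-a|}}\,.
\end{equation}
The right side is $\lessdot K\sqrt\eta$. Hence
\begin{equation}\label{b1}
b'\lessdot K^3\big(e^{-\f(|k|_1)/2}\la^{-1}+\la^{-5/4}\big)\lessdot K^3\la^{-1}\,.
\end{equation}

Now let $f$ be nonflat. By \eqref{tail}, $|V-\pi_kf|\le1/\la$. We split the integral in \eqref{layers} according to whether $|V-a|\le1/\la$ or not, and use \eqref{nonflat}:
\begin{equation}\label{b2}
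b'\lessdot K\big(\sqrt\eta\,Be^{\f(|k|_1)}\la^{-1/4}+\eta\sqrt\la\,\big)\lessdot K^5\big(Be^{\f(|k|_1)}\la^{-5/4}+\la^{-3/2}\big)\,.
\end{equation}
Use the first bound in \eqref{b1} if $e^{\f(|k|_1)}\ge\la^{1/6}$, and \eqref{b2} otherwise. This gives $b'\lessdot(1+B)K^5\la^{-13/12}$.

It remains to show that the good points lying on no KAM torus have measure $\lessdot\la^{-4}$.

\step3{Action--angle variables near a good point}
Fix a good point, with coordinates $v_0,q_0,w_0$. Since $|v_0|\le\sqrt\la+\sqrt n$, the bound \eqref{kappa} holds on the domain \eqref{U}, and Proposition~\ref{action} applies. The numbers $\eta$, $\delta$ and $T_0$ all lie between $\la^{-c}$ and $\la^c$.

Choose a basis $\mathbf b_1,\dots,\mathbf b_n$ of $\Z^n$ with $k\cdot\mathbf b_1=1$, $k\cdot\mathbf b_i=0$ for $i\ge2$, and $|\mathbf b_i|\lessdot|k|$.\footnote{The lattice $k^\perp\cap\Z^n$ has covolume $|k|$, and its non--zero vectors have length at least $1$. Take a reduced basis of it, and reduce $\mathbf b_1$ modulo this lattice.} Writing $x=q\,\mathbf b_1+\sum_{i\ge2}\hat x_i\mathbf b_i$, we have
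$$y\cdot dx=\big(p/|k|+\mathbf b_1\cdot\hat y\big)\,dq+\sum_{i\ge2}(\mathbf b_i\cdot\hat y)\,d\hat x_i\,.$$
The functions $F$ and $\hat y$ are commuting first integrals of \eqref{secular}. The actions of the invariant torus $\{(v,q)\in\cO(e,w),\ \hat y={\rm const}\}$ are
\begin{equation}\label{I}
I_1=A/|k|+\iota\,\mathbf b_1\cdot\hat y\,,\qquad I_i=\mathbf b_i\cdot\hat y\quad(i\ge2)\,,\qquad A:=\sqrt s\,J(e,w)\,,
\end{equation}
where $\iota\in\{0,\pm1\}$ is the winding number of $\cO$ in $q$. The linear map $(A,\hat y)\mapsto I$ and its inverse have norm at most $\la^c$.

Let $u_0$ be the value of $u=(I,s)$ at the good point. By \eqref{Jest}, we may solve \eqref{I} for $e$ in a complex $\la^{-c}$--neighborhood of $u_0$. There \eqref{secular} becomes a holomorphic function
$$h(I,s)=\tfrac12|\hat y|^2+G_0(\hat y,s)+s\,e\,,$$
whose second derivatives are bounded by $\la^c$.

To define the angles, fix $x^\sharp$ such that $k\cdot x^\sharp$ lies under an arc of $\cO$ which is a graph over $q$. That arc determines a section of the family of tori, contained in the Lagrangian fibre $\{x=x^\sharp\}$. Let $\Psi(I,\theta,s)$ be the image of the point of the section with actions $I$ under the commuting Hamiltonian flows of $I_1,\dots,I_n$, for times $\theta_1,\dots,\theta_n$. By the Arnol'd--Liouville theorem (\cite[Ch.~10]{A89}, \cite{Dui}), for fixed $s$ this is a symplectic embedding, $2\pi$--periodic in $\theta$, which transforms \eqref{secular} into $h$.

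The map $\Psi$ is moderate for real $u$ within $\la^{-c}$ of $u_0$. Indeed:
\begin{itemize}
\item $F$ is moderate, by Cauchy estimates. By Proposition~\ref{action}--(iii) and the Implicit Function Theorem, the functions whose graphs are the arcs of $\cO(e,w)$ are moderate, and so are the endpoints of the arcs.
\item The time along $\cO$, counted from the section, is a sum of at most five integrals of the form $\int dq/\partial_vF$ or $-\int dv/\partial_qF$, over bounded intervals. So $\theta_1$, which is $2\pi$ times this time divided by the period, is a moderate function of $(e,w)$ and of the coordinate on the arc. Its derivative in that coordinate has modulus at least $\la^{-c}$. Hence $(v,q)$ is a moderate function of $(u,\theta_1)$.
\item Along the flow of $I_1$, the velocity of $\hat x$ is a moderate function of $(v,q,w)$, bounded by $\la^c$, so $\hat x$ is obtained by a quadrature. The flows of $I_2,\dots,I_n$ are translations of $\hat x$.
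\end{itemize}
Since $\Psi$, extended by $s\mapsto s$, preserves volume, the inverse of its Jacobian matrix is also bounded by $\la^c$.

\step4{The frequency map is a submersion}
Regard $h$ as a function of $(A,\hat y,s)$. Its derivatives with respect to $A$ and $\hat y$ are
$$\nu=\frac{\sqrt s}{\partial_eJ}\,,\qquad\hat\omega=\hat y+\partial_{\hat y}G_0(\hat y,s)-s\,\frac{\partial_{\hat y}J}{\partial_eJ}\,.$$
We now consider these as functions of $w$, {\sl at fixed $e$}. By \eqref{Jest}, \eqref{nfest} and \eqref{kappa}, on the complex polydisc $|w-w_0|<1/4$,
$$\log\nu=\tfrac12\log s+\log(2\pi/T_0)+O(\vartheta)\,,\qquad\hat\omega=\hat y+O(1/\la)\,,$$
where the implied constants depend only on $n$. By Cauchy estimates, for $|w-w_0|\le1/8$,
\begin{equation}\label{jac}
\frac{\partial(\log\nu,\hat\omega)}{\partial(s,\hat y)}=\begin{pmatrix}1/(2s)&0\\0&{\rm Id}\end{pmatrix}+O(\vartheta)+O(1/\la)\,.
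\end{equation}
We fix $\vartheta=\vartheta(n)$ so small that the inverse of this matrix has norm at most $10$.

We have $\nu\ge\la^{-c}$. At fixed $e$, the map $w\mapsto(I,s)$ has derivative bounded by $\la^c$. Finally, $\omega=\partial_Ih$ is the image of $(\nu,\hat\omega)$ under a constant matrix whose inverse has norm at most $\la^c$. So \eqref{jac} yields, for real $u$ within $\la^{-c}$ of $u_0$,
$$|\partial_u(\ell\cdot\omega)|\ge\la^{-c}|\ell|\,,\qquad\forall\ \ell\in\R^n\,.$$
No information on the twist $\partial_A^2h$ has been used.

\step5{Conclusion}
By Steps~3 and~4 there are exponents $c_1,c_2$, depending only on $n$, with the following properties. Let $Q_0$ be the cube of side $\la^{-c_1}$ centered at $u_0$. If $N$ is large in terms of $n$, then \eqref{subm} holds for every cube $Q$ of side $\mu$ meeting $Q_0$. Moreover, by the Inverse Function Theorem, $\Psi(Q_0\times\T^n)$ contains the ball of radius $\la^{-c_2}$, in the variables $(y,x,s)$, around the good point.

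Fix such an $N$, with $N\ge(2n+1)c_2+4$. By \eqref{Pprime}, the function $P:=P'\circ\Psi$ satisfies $\|P\|_{C^{r_1}}\le\la^{c-M/2}$, with $c$ independent of $M$. We now fix $M=M(n)$ so that this bound, and the one in case (a), are at most $\mu^{r_1}$.

Cover $Q_0$ by a grid of side $\mu$ and apply Proposition~\ref{kam}. The points of the ball lying on no KAM torus have measure $\lessdot\mu$. The good set is covered by $\lessdot\la^{(2n+1)c_2}$ such balls, so the total is $\lessdot\la^{-4}$.
\end{proof}

\section{Measure estimates}\label{global}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
Let $R:=\e^{-1/2}$. We may assume that $R$ is large in terms of $n$, since otherwise the claims hold trivially for a suitable $C$.

\step1{Scaling}
For each $s\in[1,2]$, the map $(y,x)\mapsto(\sqrt{s/\e}\,y,x)$ sends the orbits of $H_\e$ to those of $H^s$, up to a linear change of time. So it sends $\cN_\e(f)$ into the section at $s$ of $\cN\cap\{|y|\le\sqrt2R\}$. It multiplies volumes by $(s/\e)^{n/2}\ge R^n$. Integrating over $s$, by Fubini's theorem applied to a measurable hull, we get
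\begin{equation}\label{scaling}
\meas\cN_\e(f)\le R^{-n}\meas\big(\cN\cap\{|y|\le\sqrt2R\}\big)\,.
\end{equation}

\step2{Counting cubes}
The ball $|y|\le\sqrt2R$ is covered by the unit cubes centered at the points of $Z:=\{y_*\in\Z^n:|y_*|\le2R\}$. If $k,l\in\Z^n$ are independent, then $|k\wedge l|\ge1$. Comparing volumes,
\begin{equation}\label{count}
\#\{y_*\in Z:\ |k\cdot y_*|\le a,\ |l\cdot y_*|\le a'\}\lessdot(a+|k|_1)(a'+|l|_1)\,R^{n-2}\,.
\end{equation}
In particular $\#(Z\cap\cD(\la_0))\lessdot R^{n-2}$.

Since $Z\subseteq\cD(\la)$ for $\la\ge2R$, every other point of $Z$ belongs to one of the sets
$$Z_\la:=Z\cap\cD(2\la)\setminus\cD(\la)\,,\qquad\la=2^i\la_0<2R\,,\quad i\ge0\,.$$
Put $K_\la:=K(2\la)\ge K(\la)$. By \eqref{count}, $\#Z_\la\lessdot K_\la^{2n}\la^2R^{n-2}$.

Let $y_*\in Z_\la$ be resonant at scale $\la$, with vector $k$. One of the two vectors in the definition of $\cD(2\la)$ is independent of $k$. So, again by \eqref{count}, the number of such points is $\lessdot K_\la^{2n+1}\la R^{n-2}$.

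\step3{Summation over the scales}
Let $b_\la$ be the number $b$ of Proposition~\ref{cube} in the resonant case. By that proposition, \eqref{scaling} and $R^{-2}=\e$,
\begin{equation}\label{sum}
\meas\cN_\e(f)\lessdot\e\,\Big(1+\sum_{\la=2^i\la_0<2R}\big(K_\la^{2n}\la^{-2}+K_\la^{2n+1}\la\,b_\la\big)\Big)\,.
\end{equation}
By \eqref{Kbound} and the choice of $r_0$, we have $K_\la^{2n+6}\lessdot\la^{1/24}$. So the first term in the sum is $\lessdot1/\la$.

For an arbitrary $f$, the second term is at most $K_\la^{2n+4}\le K(1/\e)^{2n+4}$, and there are $\lessdot|\log\e|$ scales. This proves (i).

For a nonflat $f$, the second term is
$$\lessdot(1+B)K_\la^{2n+6}\la^{-1/12}\lessdot(1+B)\la^{-1/24}\,.$$
The series converges, and this proves (ii).

For (iii), we may assume $L\ge2\la_0$, by (ii). Let $\la_1=2^i\la_0$ satisfy $L/4<\la_1\le L/2$. If $y_*\in\cD(\la_1)$, then $|k\cdot y|,|l\cdot y|\le L$ on the unit cube centered at $y_*$, for two independent vectors with $|k|_1,|l|_1\le MK(\la_1)\le\la_1$. Under the scaling of Step~1, such a cube comes from $\cD_{\e,L}$. So the term $1$ and the scales $\la<\la_1$ can be dropped from \eqref{sum}, and what is left is $\lessdot(1+B)L^{-1/24}\e$.
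\end{proof}

\appendix

\section{Proof of Proposition~\ref{kam}}\label{appKAM}

Here $C$ depends only on $n$, distances are measured in the maximum norm, and $\mu$ is as small as needed. Our convention for Poisson brackets is that $\{g,\chi\}$ is the derivative of $g$ along the flow of $\chi$. Set
$$\beta:=4n+16\,,\qquad m:=24\beta\,,\qquad r_1:=2m\,,$$
$$\sigma_i:=\mu^{(3/2)^i}\,,\qquad\rho_i:=\sigma_i^\beta\,,\qquad L_i:=\sigma_i^{-2}\,,\qquad\alpha_i:=\sigma_i^{3\beta/2-4}\,.$$

\step1{Analytic approximation}
We use the following lemma of Jackson, Moser and Zehnder; see \cite[\S~3]{Sal}. {\sl If $P\in C^m(\R^{n+1}\times\T^n)$ has finite norm, there are entire functions $S_\sigma P$, $0<\sigma\le1$, real on real points and periodic in $\theta$, which tend to $P$ in $C^1$ as $\sigma\to0$. They satisfy $|S_\sigma P|\le C\|P\|_{C^m}$ on the strip of width $\sigma$ and, for $\sigma'\le\sigma$, $|S_\sigma P-S_{\sigma'}P|\le C\sigma^m\|P\|_{C^m}$ on the strip of width $\sigma'$.}

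Multiply $P$ by a cut--off function of $u$, supported in the $\mu$--neighborhood of $Q$ and equal to $1$ on its $\mu/2$--neighborhood. Then $\|P\|_{C^m}\le C\mu^m$. Put $P^{(i)}:=S_{2\sigma_i}P$.

\step2{The iteration}
We construct closed sets $Q=D_0\supseteq D_1\supseteq\cdots$, the domains
$$\cW_i:=\{u\in\C^{n+1}:\dist(u,D_i)<\rho_i\}\times\{|\Im\theta|<\sigma_i\}\,,$$
and injective real--analytic maps $\Phi_i:\cW_i\to\cW_0$. These maps preserve $s$, are symplectic for fixed $s$, and satisfy on $\cW_i$
\begin{equation}\label{induct}
\begin{gathered}
(h+P^{(i)})\circ\Phi_i=h_i(u)+P_i(u,\theta)\,,\qquad|P_i|\le\sigma_i^{12\beta}\,,\\
|\partial_u^2(h_i-h)|\le\mu^2\,,\qquad\|D\Phi_i-{\rm Id}\|\le1/2\,.
\end{gathered}
\end{equation}
We start with $\Phi_0={\rm id}$, $h_0=h$ and $P_0=P^{(0)}$. Given step $i$, write $\sigma=\sigma_i$ and $\omega_i=\partial_Ih_i$, and let
$$D_{i+1}:=\{u\in D_i:\ |\ell\cdot\omega_i(u)|\ge\alpha_i\ \text{ for all }\ell\in\Z^n\text{ with }0<|\ell|_1\le L_i\}\,.$$

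Cover $D_i$ by the cubes of a grid of side $\rho_i/2$ which meet it. Their total volume is at most $2\meas Q$. On each of them $\partial_u\omega_i$ oscillates by at most $C\mu^2$, by \eqref{subm}, Cauchy estimates and \eqref{induct}. So, for each $\ell$, one partial derivative of $\ell\cdot\omega_i$ has modulus at least $\mu/C$ on the whole cube. Hence
\begin{equation}\label{removed}
\meas(D_i\setminus D_{i+1})\le C\,\frac{L_i^n\alpha_i}{\mu\rho_i}\meas Q\le\sigma_i^2\meas Q\,.
\end{equation}

On the set $\cW':=\{\dist(u,D_{i+1})<3\rho_{i+1}\}\times\{|\Im\theta|<\sigma/2\}$ the divisors $|\ell\cdot\omega_i|$, $0<|\ell|_1\le L_i$, are at least $\alpha_i/2$, because $L_i\rho_{i+1}/\mu\le\sigma\alpha_i$. Let $\hat P_i$ be the truncation of the Fourier series of $P_i$ at order $L_i$, and $\langle P_i\rangle$ its average in $\theta$. On $\cW'$ we have $|P_i-\hat P_i|\le\sigma^{24\beta}$. The zero--average solution of $\{h_i,\chi\}=\langle P_i\rangle-\hat P_i$ satisfies there
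$$|\chi|\le CL_i^n\sigma^{12\beta}/\alpha_i\le\sigma^{10\beta}\,.$$
On the smaller domain of radii $2\rho_{i+1}$ and $\sigma/4$, the first and second derivatives of $\chi$ are at most $C\sigma^{7\beta}$. So, for $0\le t\le1$, the flow $\Theta^t$ of $\chi$ maps $\cW_{i+1}$ injectively into that domain, and it is $C\sigma^{7\beta}$--close to the identity in $C^1$.

Put $\Phi_{i+1}:=\Phi_i\circ\Theta^1$ and $h_{i+1}:=h_i+\langle P_i\rangle$. Then
$$P_{i+1}=P_i-\hat P_i+\int_0^1\big\{P_i+(1-t)(\langle P_i\rangle-\hat P_i),\chi\big\}\circ\Theta^t\,dt+(P^{(i+1)}-P^{(i)})\circ\Phi_{i+1}\,.$$
The bounds on $\partial_u^2(h_{i+1}-h)$ and on $D\Phi_{i+1}$ follow by summing, respectively multiplying, the estimates of all the steps so far.

By Cauchy estimates the integral is at most $C\sigma^{19\beta}$. The map $\Phi_{i+1}$ is real on real points and $\|D\Phi_{i+1}\|\le2$, so it sends $\cW_{i+1}$ into the strip of width $2\sigma_{i+1}$. Hence the last term is at most $C\sigma^{24\beta}$. Thus $|P_{i+1}|\le\sigma^{18\beta}=\sigma_{i+1}^{12\beta}$, which completes the induction.

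\step3{The limit}
Let $D_\infty:=\bigcap D_i$. On $D_\infty\times\T^n$, Cauchy estimates show that $\Phi_{i+1}-\Phi_i$ and its first derivatives are at most $C\sigma_i^{6\beta}$. So, for $u\in D_\infty$, the maps $\Phi_i(u,\cdot)$ converge in $C^1$ to a map $\Phi_\infty(u,\cdot)$. It is an embedding, because $\|D\Phi_\infty-{\rm Id}\|\le1/2$.

Moreover $\omega_i(u)\to\omega_\infty(u)$, with $|\omega_\infty-\omega_i|\le C\sigma_i^{11\beta}$. Hence $|\ell\cdot\omega_\infty|\ge\alpha_i/2$ for $0<|\ell|_1\le L_i$. Since $\alpha_i\ge L_{i-1}^{-2\beta}$, the vector $\omega_\infty(u)$ is Diophantine. Passing to the limit in the relation between Hamiltonian vector fields given by \eqref{induct}, we see that $\Phi_\infty(u,\T^n)$ is a KAM torus of $h+P$.

Let $\Sigma_i$ be the image under $\Phi_i$ of the real points of $\cW_i$. These sets decrease. Since $\Phi_i$ preserves volume, \eqref{removed} gives
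$$\meas\bigcap\Sigma_i\ge(1-2\mu^2)\meas(Q\times\T^n)\,.$$
If $z\in\bigcap\Sigma_i$, then $z=\Phi_i(z_i)$ with $|z_{i+1}-z_i|\le C\sigma_i^{7\beta}$. So $z_i$ converges to some $z_\infty\in D_\infty\times\T^n$, and $z=\Phi_\infty(z_\infty)$ lies on a KAM torus.

Finally, $\Sigma_0$ contains $Q\times\T^n$ and has measure at most $(1+C\mu^{\beta-1})\meas(Q\times\T^n)$. The claim follows.\qed

\section{Proofs of two auxiliary lemmata}\label{appLem}

\subsection{Proof of Lemma~\ref{nf}}\label{appnf}

Let $H_0:=\frac12|y|^2$ and $\tau:=K^2/\alpha^2$. For a trigonometric polynomial $g=\sum g_l(y)e^{\ii l\cdot x}$ put
$$\|g\|_\rho:=\sum_le^{\f(|l|_1)}\sup_{|y-y_*|_\infty<\rho}|g_l|\,.$$
This is an algebra norm, since $\f$ is non--decreasing and subadditive. For polynomials of degree at most $MK$, Cauchy estimates give
\begin{equation}\label{bracket}
\|\{g,g'\}\|_{\rho-d}\lessdot(K/d)\,\|g\|_\rho\|g'\|_\rho\,.
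\end{equation}
For $|y-y_*|_\infty<8\varrho$ we have $|l\cdot y|\ge\alpha/2$ whenever $l\notin\Lambda$ and $|l|_1\le MK$.

We take for $\Phi_s$ the time--one map of $\chi=\sum_{j=1}^Ms^j\chi_j$. In the Lie series of $(H_0+sf^K)\circ\Phi_s$, the coefficient of $s^j$, $1\le j\le M$, is $\{H_0,\chi_j\}+E_j$. Here $E_1=f^K$. For $j\ge2$, $E_j$ is a universal linear combination of brackets of two kinds:
\begin{align*}
&\{\cdots\{f^K,\chi_{i_1}\},\dots,\chi_{i_a}\}&&\text{with }\ \textstyle\sum i_b=j-1\,,\\
&\{\cdots\{\{H_0,\chi_{i_1}\},\chi_{i_2}\},\dots,\chi_{i_a}\}&&\text{with }\ \textstyle\sum i_b=j\,,\ a\ge2\,.
\end{align*}
Let $g_j$ be the part of $E_j$ with harmonics in $\Lambda$. Let $\chi_j$ be the solution of $\{H_0,\chi_j\}=g_j-E_j$ without such harmonics.

We argue by induction on $j$, reducing the radius from $8\varrho$ to $4\varrho$ in a number of equal steps depending only on $M$. The claim is that these polynomials have degree at most $jK$ and satisfy
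$$\|E_j\|\,,\ \|g_j\|\,,\ \|\{H_0,\chi_j\}\|\,,\ \alpha\|\chi_j\|\ \lessdot\ \tau^{j-1}\,.$$
Indeed, by \eqref{bracket}, each bracket with $\chi_i$ costs a factor $\lessdot(K/\varrho)\tau^{i-1}/\alpha\lessdot\tau^i$. Defining the $G_l$ as the Fourier coefficients of $\sum_{j=2}^Ms^jg_j$, we obtain the first bound in \eqref{nfest}.

For $|\Im x|_\infty\le1/K$, the sup--norm of these polynomials is at most $e^M$ times the norm above. So, for complex $s$ with $|s|\le1/\tau$ and for $|y-y_*|_\infty\le2\varrho$,
$$|\partial_x\chi|\lessdot|s|K/\alpha\,,\qquad|\partial_y\chi|\lessdot|s|K/\alpha^2\,.$$
Let $s_*:=\epsilon_0/\tau$, with $\epsilon_0=\epsilon_0(n,M)$ small; note that $s_*\ge8$. For $|s|\le s_*$ and $|t|\le1$, the flow $\Theta^t$ of $\chi$ maps the domain of the lemma into the one of doubled radii. For $|s|<4$ it moves points by $\lessdot K/\alpha$. The function
$$(H_0+sf^K)\circ\Phi_s-H_0=\int_0^1\{H_0,\chi\}\circ\Theta^t\,dt+sf^K\circ\Phi_s$$
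is holomorphic and $\lessdot s_*$ for $|s|\le s_*$. Its Taylor polynomial of degree $M$ in $s$ is $\sum s^jg_j$. So, for $|s|<4$, the remainder satisfies
$$|\mathcal R|\lessdot s_*(4/s_*)^{M+1}\lessdot\tau^M\le\la^{-M/2}\,.\eqno\qed$$

\subsection{Proof of Lemma~\ref{prev}}\label{appprev}

We use an energy integral, as in Kaufman's proof of the projection theorem \cite{Kau}. Write $\f_k:=\f(|k|_1)$. Then $\|f_*\|_\f=\sum_{k\in\cG}e^{-\f_k}<\infty$, and
$$V_{k,t}:=\pi_k(f+tf_*)=\pi_kf+te^{-2\f_k}\cos q\,.$$
Set
$$\mathcal E_k(t):=\iint_{\T^2}|V_{k,t}(q)-V_{k,t}(q')|^{-1/2}\,dq\,dq'\,.$$
For real $a$ and $a'\ne0$ one has $\int_{-T}^T|a+ta'|^{-1/2}dt\le4\sqrt{T/|a'|}$. Also, $|\cos q-\cos q'|^{-1/2}$ is integrable on $\T^2$. Hence $\int_{-T}^T\mathcal E_k\,dt\le C\sqrt T\,e^{\f_k}$.

It follows that $\sum_ke^{-2\f_k}\mathcal E_k(t)$ is locally integrable in $t$. So, for almost every $t$, there is $B'$ such that $\mathcal E_k(t)\le B'e^{2\f_k}$ for all $k\in\cG$. If $X:=\{q:|V_{k,t}(q)-a|\le\eta\}$, then
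$$(\meas X)^2(2\eta)^{-1/2}\le\mathcal E_k(t)\le B'e^{2\f_k}\,.$$
This is \eqref{nonflat} with $B=2^{1/4}\sqrt{B'}$.\qed

\end{document}
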